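\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,latexsym,a4}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{exa}[teo]{Example}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{conj}[teo]{Conjecture}

\newcommand{\mr}{\mathbb{R}}
\newcommand{\mc}{\mathbb{C}}
\newcommand{\mz}{\mathbb{Z}}
\newcommand{\mh}{\mathbb{H}}
\newcommand{\mq}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Ee}{{\mathcal E}}
\newcommand{\Ll}{{\mathcal L}}
\newcommand{\Mm}{{\mathcal M}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\Vv}{{\mathcal V}}
\newcommand{\Vol}{{\rm Vol}}

\title{Scissors Congruences, Mahler Measures\\ and Chinburg's Weak Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent For any odd quadratic Dirichlet character $\chi$, one constructs a polynomial $P\in\mq[x,y]$ whose Mahler measure is a non-zero rational multiple of $L'(\chi,-1)$. This proves the weak form of Chinburg's conjecture, with a rational function whose denominator is a constant. The polynomial is a product of conics, one for each tetrahedron of a decorated ideal triangulation of a Bianchi manifold. One shows next that, in two or more variables, the Mahler measure of a polynomial with algebraic coefficients is a quarter of the Mahler measure of a polynomial with rational coefficients. One deduces the weak conjecture for all the values $L'(\chi,-n)$ of real characters at trivial zeros. One also deduces that every $K_2$-regulator period of a curve over $\Qb$, and in particular $L'(E,0)$ for every elliptic curve $E$ over $\mq$, is a rational multiple of the Mahler measure of a polynomial in $\mq[x,y]$. The strong form of the conjecture, which asks for integer coefficients, is not proved.
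\end{abstract}

\noindent \emph{Keywords: Mahler measure, Chinburg's conjecture, scissors congruences, Dehn invariant, Bianchi groups, regulators.}

\section{Introduction}\label{intro}

In \cite{Sm}, Smyth computed the (logarithmic) Mahler measure of $1+x+y$ and found $L'(\chi_{-3},-1)$. Shortly afterwards Chinburg \cite{Ch} asked whether every odd quadratic character $\chi_{-f}$, of conductor $f$, occurs in this way. Put
$$d_f=L'(\chi_{-f},-1)=\frac{f^{3/2}}{4\pi}\,L(\chi_{-f},2)\ .$$

\begin{conj}[Chinburg]\label{chin}
{\rm Weak form:} for every $f$ there is a rational function $R\in\mq(x,y)^*$ such that $m(R)/d_f\in\mq^*$. {\rm Strong form:} one can take $R\in\mz[x,y]$.
\end{conj}

\noindent The same question arises for $L'(\chi,-n)$, with $n+1$ variables, whenever the real character $\chi$ has a trivial zero at $-n$.

\smallskip

\noindent An argument for the weak form was proposed in \cite{Ch}, but the later literature treats both forms as open \cite{BM,HMR}. Ray \cite{Ra} settled $f=3,4,7,8,20,24$. Further conductors come from the work of Boyd and Rodriguez-Villegas \cite{Bo2,BRV}, in part through $A$-polynomials of arithmetic hyperbolic manifolds, and from \cite{BM,HMR}. Hokken, Mehrabdollahei and Ringeling \cite{HMR} also obtain the weak form when cyclotomic coefficients are allowed. With rational coefficients, as far as we know, only finitely many conductors have been reached.

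\smallskip

\noindent The situation is similar for elliptic curves. Deninger \cite{De} expressed Mahler measures by regulators, and Boyd \cite{Bo1} found numerically many relations $m(P)=rL'(E,0)$ with $r\in\mq^*$. Some have been proved, see e.g. \cite{RV,RZ} and the book \cite{BZ}. In the opposite direction, Pengo \cite{Pe} starts from a curve $E/\mq$ with complex multiplication by a maximal order. He builds a plane model $P\in \mz[x,y]$ of $E$ with $m(P)=rL'(E,0)+\log|s|$, where $s$ is algebraic.

\smallskip

\noindent Most known examples come from a single curve on which all the unwanted logarithmic terms vanish. Such curves are rigid and hard to find. We borrow instead the mechanism by which Baseilhac and Benedetti \cite{BB} build their scissors congruence classes. They decorate a triangulation by a cocycle, and each tetrahedron receives three products over opposite edges, with sum zero. A single tetrahedron has a non-trivial Dehn invariant, but these invariants cancel around the edges. Here the three products become the coefficients of a linear polynomial. The unwanted terms of its Mahler measure are the Dehn invariant of the tetrahedron, and they cancel for the same reason.

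\medskip

\noindent {\bf Notations.} We regard $\Qb$ as a subfield of $\mc$. For $R\in\mc(x_1,\dots,x_n)^*$, $m(R)$ is the mean of $\log|R|$ on the torus $|x_1|=\dots=|x_n|=1$. We set
$$\Mm_n=\{\,r\,m(P)\ ;\ r\in\mq_{>0},\ 0\neq P\in\mq[x_1,\dots,x_n]\,\}\ ,\qquad \Vv_n=\Mm_n-\Mm_n\ .$$
As $m(PQ)=m(P)+m(Q)$, the set $\Mm_n$ is closed under addition, and $\Vv_n$ is the $\mq$-vector space of the numbers $r\,m(R)$ with $r\in\mq$, $R\in\mq(x_1,\dots,x_n)^*$. We denote by $\Ll$ the $\mq$-vector space $\{\log|\beta|\,;\,\beta\in\Qb^{\,*}\}$. Jensen's formula is used without further mention.

\medskip

\noindent {\bf Description of the paper.} In \S \ref{deco} we decorate the ideal triangulations of cusped hyperbolic $3$-manifolds. In \S \ref{scis} we sum the Mahler measures attached to the tetrahedra, and we prove

\begin{teo}\label{main}
Let $k=\mq(\sqrt{-f})$ have discriminant $-f$, and let $j$ be the index of a torsion-free subgroup of finite index of $PSL(2,\Oo_k)$. There is an explicit $P\in\mq[x,y]$ such that
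$$m(P)=\frac{2j}{3}\,d_f\ .$$
In particular, the weak form of Conj. \ref{chin} holds for every $f$.
\end{teo}

\noindent For other manifolds the same construction gives algebraic coefficients. Taking the norm to $\mq$ is not enough, since every Galois conjugate adds its own measure. In \S \ref{desc} we show how to remove these contributions.

\begin{teo}\label{descent}
Let $n\geq2$ and $0\neq P\in\Qb[x_1,\dots,x_n]$. There is $Q\in\mq[x_1,\dots,x_n]$ with $m(Q)=4m(P)$. If $P$ has real coefficients, one can achieve $m(Q)=2m(P)$.
\end{teo}

\noindent In one variable, the analogous statement for rational functions is due to Dubickas \cite{Du}. Th. \ref{descent} is the main tool for the next two results, proved in \S \ref{high} and \S \ref{reg}.

\begin{teo}\label{weights}
Let $n\geq1$ and let $\chi$ be a real primitive Dirichlet character with $\chi(-1)=(-1)^n$. There is $R\in\mq(x_1,\dots,x_{n+1})^*$ such that $m(R)/L'(\chi,-n)\in\mq^*$.
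\end{teo}

\noindent For non-zero meromorphic functions $a,b$ on a Riemann surface, put
$$\eta(a,b)=\log|a|\ d\arg b-\log|b|\ d\arg a\ .$$

\begin{teo}\label{regul}
Let $X$ be a smooth connected projective curve over $\Qb$, let $a,b\in\Qb(X)^*$, and let $\gamma$ be an integral $1$-cycle on $X(\mc)$ avoiding their zeros and poles. Then
$$\frac{1}{2\pi}\int_\gamma\eta(a,b)\ \in\ \Mm_2\ .$$
\end{teo}

\begin{cor}\label{ell}
For every elliptic curve $E$ over $\mq$ there is $P\in\mq[x,y]$ such that $m(P)/L'(E,0)\in\mq^*$.
\end{cor}

\noindent Unlike the polynomials of \cite{Pe}, ours are not plane models of $E$. In \S \ref{comp} we apply the results to hyperbolic volumes, and we say what remains open. The Appendix contains the two integrals on which \S \ref{scis} and \S \ref{high} rest.

\section{Decorated ideal triangulations}\label{deco}

\noindent Let $M=\mh^3/\Gamma$ be an orientable non-compact hyperbolic $3$-manifold of finite volume. Up to conjugation, $\Gamma\subset PSL(2,k)$ for a number field $k\subset\mc$ \cite[Ch. 3]{MR}. The fixed points of the parabolic elements of $\Gamma$ then lie in $\mathbb{P}^1(k)$. We call them the \emph{cusps}.

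\medskip

\noindent {\bf Triangulations and weights.} By Epstein and Penner \cite{EP}, $M$ is obtained from finitely many convex ideal polyhedra, whose vertices are cusps, by isometric pairings of their faces. In each polyhedron choose a vertex, triangulate by diagonals the faces not containing it, and take the cones from that vertex. We get a finite family $T$ of non-degenerate ideal tetrahedra, whose volumes add up to $\Vol(M)$. The subdivisions of two paired faces need not agree.

\smallskip

\noindent Let $\Ee$ be the following finite set of geodesics, each with a \emph{weight} $w(e)$:

\smallskip

(1) the edges of the Epstein--Penner decomposition of $M$, with $w(e)=2$;

(2) the edges of $T$ which run through the interior of a polyhedron, with $w(e)=2$;

(3) the edges of $T$ which are diagonals of a face of a polyhedron, with $w(e)=1$.

\smallskip

\noindent In (3), two paired faces are counted separately. Every edge of every tetrahedron of $T$ lies over exactly one element of $\Ee$, and
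\begin{equation}\label{angles}
\textrm{the dihedral angles lying over $e\in\Ee$ add up to } w(e)\,\pi\ .
\end{equation}

\noindent {\bf Decorations.} Let $\widetilde\Gamma$ be the preimage of $\Gamma$ in $SL(2,k)$.

\begin{defi}{\rm A \emph{decoration} assigns to each cusp $s$ a vector $v_s\in k^2$ spanning the line $s$, in such a way that $v_{gs}=\pm gv_s$ for all $g\in\widetilde\Gamma$. For the geodesic $e$ joining two cusps $s,s'$ we set $\lambda(e)=|\det(v_s,v_{s'})|$.}
\end{defi}

\noindent The stabilizer of a cusp in $\widetilde\Gamma$ consists of unipotent matrices up to sign. So we get a decoration by choosing $v_s$ freely for one cusp in each orbit. If $\Gamma\subset PSL(2,\Oo_k)$, we can take all the $v_s$ in $\Oo_k^2$. The number $\lambda(e)$ is positive, algebraic and $\Gamma$-invariant, so $\lambda$ is a function on $\Ee$. The determinants are the Ptolemy coordinates of \cite{Zi}, and they play the role of the cocycle entries of \cite{BB}.

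\begin{lem}\label{triangle}
Let $\Delta\in T$ have vertices $s_0,\dots,s_3$, write $\lambda_{ij}=\lambda([s_i,s_j])$, and set
$$a_\Delta=\lambda_{01}\lambda_{23}\ ,\qquad b_\Delta=\lambda_{02}\lambda_{13}\ ,\qquad c_\Delta=\lambda_{03}\lambda_{12}\ .$$
These numbers are the sides of a non-degenerate Euclidean triangle. The angle opposite to each side is the dihedral angle of $\Delta$ at the two edges which define that side.
\end{lem}

\noindent {\it Proof.} The ratios $a_\Delta:b_\Delta:c_\Delta$ do not change if we rescale one of the four vectors, or apply an element of $SL(2,\mc)$ to all of them. So we may assume that they are $(1,0)$ and $(z_i,1)$, $i=1,2,3$. Then $a_\Delta=|z_2-z_3|$, $b_\Delta=|z_1-z_3|$ and $c_\Delta=|z_1-z_2|$. The angle at $z_i$ of the triangle $z_1z_2z_3$ is the dihedral angle at $[\infty,z_i]$. Opposite edges of an ideal tetrahedron have equal dihedral angles. \hfill $\Box$

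\section{Scissors congruences and Mahler measures}\label{scis}

\noindent Consider a Euclidean triangle with sides $a,b,c$ and opposite angles $\alpha,\beta,\gamma$. Let $V(\alpha,\beta,\gamma)$ be the volume of the ideal tetrahedron with these dihedral angles. The formula of Cassaigne and Maillot \cite{Ma}, whose proof is recalled in the Appendix, reads
\begin{equation}\label{CM}
\pi\, m(a+bx+cy)=V(\alpha,\beta,\gamma)+\alpha\log a+\beta\log b+\gamma\log c\ .
\end{equation}
Its link with ideal tetrahedra has been used, for other purposes, in \cite{BPS,CKL}. For the triangle of Lemma \ref{triangle}, the last three terms are the sum of (dihedral angle)$\,\cdot\log\lambda$ over the six edges of $\Delta$. This is a real-valued form of its Dehn invariant.

\begin{prop}\label{sum}
We have
$$\sum_{\Delta\in T} m(a_\Delta+b_\Delta x+c_\Delta y)=\frac{\Vol(M)}{\pi}+\sum_{e\in\Ee}w(e)\log\lambda(e)\ .$$
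\end{prop}

\noindent {\it Proof.} Add up (\ref{CM}) over $T$ and divide by $\pi$. The volumes give $\Vol(M)/\pi$. By (\ref{angles}), the coefficient of $\log\lambda(e)$ is $w(e)$. \hfill $\Box$

\medskip

\noindent {\bf Heron conics.} For $A,B,C>0$ define
$$H_{A,B,C}(x,y)=A^2+B^2x^2+C^2y^2-2ABx-2ACy-2BCxy\ .$$
Then $H_{a^2,b^2,c^2}(x^2,y^2)$ is the product of the four polynomials $a\pm bx\pm cy$. Neither $(x,y)\mapsto(x^2,y^2)$ nor a change of signs alters the Mahler measure. Hence
\begin{equation}\label{heron}
m(H_{a^2,b^2,c^2})=4\,m(a+bx+cy)\ .
\end{equation}

\noindent {\it Proof of Theorem \ref{main}.} Let $\Gamma$ be a torsion-free subgroup of index $j$ of $PSL(2,\Oo_k)$; such subgroups exist by Selberg's lemma. Choose the decoration in $\Oo_k^2$. Each $\lambda(e)^2$ is the norm of a non-zero element of $\Oo_k$, hence a positive integer. Set
\begin{equation}\label{poly}
P(x,y)=\prod_{e\in\Ee}\lambda(e)^{-4w(e)}\ \prod_{\Delta\in T}H_{a_\Delta^2,\,b_\Delta^2,\,c_\Delta^2}(x,y)\ .
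\end{equation}
The conics have integer coefficients and the first product is the inverse of an integer, so $P\in\mq[x,y]$. By (\ref{heron}) and Prop. \ref{sum}, $m(P)=4\Vol(M)/\pi$. Humbert's formula \cite[Ch. 11]{MR} states that $PSL(2,\Oo_k)$ has covolume
$$\frac{f^{3/2}\zeta_k(2)}{4\pi^2}=\frac{f^{3/2}L(\chi_{-f},2)}{24}=\frac{\pi}{6}\,d_f\ .$$
Thus $\Vol(M)=j\pi d_f/6$, and $m(P)=2jd_f/3$. \hfill $\Box$

\begin{exa}\label{seven}{\rm For the figure-eight knot complement one has $f=3$ and $j=12$. There are two regular tetrahedra, and one can take $\lambda\equiv1$. We find $m(H_{1,1,1}^2)=8d_3$, which is Smyth's formula.

\noindent The cancellation is better seen for $f=7$. Let $D$ be the Bloch--Wigner dilogarithm. By \cite{Za},
$$2D\Bigl(\frac{1+\sqrt{-7}}{2}\Bigr)+D\Bigl(\frac{-1+\sqrt{-7}}{4}\Bigr)=\frac{\pi}{2}\,d_7\ .$$
The corresponding triangles have sides $(1,\sqrt2,\sqrt2)$ and $(1,\sqrt2,2)$. If $\cos\varphi=1/(2\sqrt2)$, their logarithmic terms in (\ref{CM}) are $\varphi\log2$ and $(3\pi/2-2\varphi)\log2$. The angle $\varphi$ drops out, and
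$$m\Bigl(\frac{1}{64}\,H_{1,2,2}^2\,H_{1,2,4}\Bigr)=2d_7\ .$$}
\end{exa}

\section{Descent of the coefficients}\label{desc}

\noindent We proceed in two steps. First we rescale the variables by a number which has modulus $1$ at the chosen place, and is very large or very small at the other ones, as a Salem number would be. This turns the contribution of the conjugates into an element of $\Ll$. Then we cancel that element.

\begin{lem}\label{isolate}
Let $K\subset\mr$ be a number field and $0\neq P\in K[x_1,\dots,x_n]$. There is $Q\in\mq[x_1,\dots,x_n]$ with $m(Q)-2m(P)\in\Ll$.
\end{lem}

\noindent {\it Proof.} Write $P=\sum_\nu c_\nu x^\nu$. Choose $a\in\mz^n$ such that $\nu\mapsto a\cdot\nu$ is injective on the support of $P$. For an embedding $\sigma:K\to\mc$ and $u\in\mc^*$, put
$$P_{\sigma,u}=\sum_\nu\sigma(c_\nu)\,u^{a\cdot\nu}x^\nu\ .$$
There is $C>1$ with the following property. If $|u|>C$ (resp. $|u|<1/C$), then for every $\sigma$ the term of $P_{\sigma,u}$ with largest (resp. smallest) $a\cdot\nu$ exceeds, on the torus, the sum of the moduli of the other terms.

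\noindent In that case $P_{\sigma,u}$ is this term times $1+S$, where $|S|<1$ on the torus, and $a\cdot\mu$ has the same strict sign for all the exponents $\mu$ of $S$. No positive power of $S$ has a constant term. Expanding $\log(1+S)$, we get $m(1+S)=0$. So $m(P_{\sigma,u})$ is the logarithm of the modulus of one coefficient, and it belongs to $\Ll$ when $u$ is algebraic.

\smallskip

\noindent Let $\iota$ be the inclusion $K\subset\mr$. By weak approximation there is $\tau\in K$ with $|\iota(\tau)|<2$ and $|\sigma(\tau)|>C+1$ for all $\sigma\neq\iota$. Let $u$ be a root of $u^2-\tau u+1$. It is not real, so $[K(u):K]=2$. Define
$$Q=\prod_{\sigma:K(u)\to\mc}P_{\sigma|K,\ \sigma(u)}\ \in\ \mq[x_1,\dots,x_n]\ .$$
The two embeddings above $\iota$ have $|\sigma(u)|=1$, and each contributes $m(P)$. For the other ones $|\sigma(u)|+|\sigma(u)|^{-1}>C+1$. Hence $|\sigma(u)|>C$ or $|\sigma(u)|<1/C$, and their contributions lie in $\Ll$. \hfill $\Box$

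\medskip

\noindent In one variable, the exponential of the Mahler measure of a polynomial over $\mq$ is at least as large as all its conjugates. The next lemma shows that a second variable removes this constraint.

\begin{lem}\label{logs}
For every $\beta\in\Qb^{\,*}$ there is $P\in\mq[x,y]$ with $m(P)=\log|\beta|$.
\end{lem}

\noindent {\it Proof.} We may replace $\beta$ by $|\beta|$, and assume that it is irrational. Let $A\in\mq[t]$ be its monic minimal polynomial, with roots $\beta=\beta_1,\dots,\beta_d$. For a small rational $r>0$, the set $\{|A|\leq r\}$ is a disjoint union of closed discs $D_i\ni\beta_i$. Each of them is mapped biholomorphically by $A$ onto the disc of radius $r$, and $0\notin D_1$. Fix a positive rational $C$ with $C|t|>2$ on $D_1$. Then fix $0<\delta<1/2$ with $C\delta|t|<1$ on all the $D_i$.

\smallskip

\noindent By Runge's theorem there is a polynomial $h$ such that
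\begin{equation}\label{runge1}
|(t-\beta)h|<\delta\ \textrm{ on } D_1\ ,\qquad |1-(t-\beta)h|<\delta\ \textrm{ on } D_2\cup\dots\cup D_d\ .
\end{equation}
These conditions are convex, open and invariant under complex conjugation, so we may take $h\in\mq[t]$. Choose a monic $B\in\mq[t]$ of degree $d-1$ close to $A/(t-\beta)\in\mr[t]$. If it is close enough, its roots lie in the interiors of $D_2,\dots,D_d$. Moreover (\ref{runge1}) remains true on $D_1$ and on $\partial D_2,\dots,\partial D_d$ when $t-\beta$ is replaced by $A/B$. The function
$$g(t)=C\,t\,\Bigl(1-\frac{A(t)h(t)}{B(t)}\Bigr)$$
is then holomorphic on $D_1$, and
$$|g|>1\ \textrm{ on } D_1\ ,\qquad |g|<1\ \textrm{ on } \partial D_i\ \ (i\geq2)\ ,\qquad g(\beta)=C\beta\ .$$
Since $Bg\in\mq[t]$ and $A$ is monic, the product over the $d$ roots of $A(t)=rx$
$$P_0(x,y)=\prod_{A(t)=rx}B(t)\bigl(y-g(t)\bigr)$$
belongs to $\mq[x,y]$. Its leading coefficient in $y$ is $\pm\prod_{B(\rho)=0}(A(\rho)-rx)$. This has measure $(d-1)\log r$, because $|A(\rho)|<r$ for each $\rho$. For $|x|=1$, the only root $y$ of modulus greater than $1$ is $g(t_1(x))$, where $t_1(x)\in D_1$ solves $A(t)=rx$. The function $\log|g(t_1(x))|$ is harmonic on the closed unit disc, so its mean on the circle is $\log|g(\beta)|$. Therefore
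$$m(P_0)=(d-1)\log r+\log(C\beta)\ ,$$
and $P=P_0/(Cr^{d-1})$ is as required. \hfill $\Box$

\medskip

\noindent {\it Proof of Theorem \ref{descent}.} Suppose that $P$ has real coefficients. Lemma \ref{isolate} gives a polynomial over $\mq$ of measure $2m(P)+\log|\beta|$ for some algebraic $\beta$. Multiply it by the polynomial which Lemma \ref{logs} gives for $\beta^{-1}$. In general, apply this to the product of $P$ with the polynomial having the conjugate coefficients. That product is real and has measure $2m(P)$. \hfill $\Box$

\medskip

\noindent We record for later use that, for $n\geq2$,
\begin{equation}\label{absorb}
\Mm_n+\Ll=\Mm_n\ ,\qquad m(P)\in\Mm_n\ \textrm{ for all }\ 0\neq P\in\Qb[x_1,\dots,x_n]\ .
\end{equation}

\section{Higher weights}\label{high}

\noindent For $l\geq1$ and $|\xi|=1$, put
$$S_l(\xi)={\rm Re}\Bigl(\frac{1}{(i\pi)^{l}}\sum_{k\geq1,\ k\ {\rm odd}}\frac{\xi^k}{k^{l+1}}\Bigr)\ .$$
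Let $n\geq1$, let $b$ be a rational number with $|b|<1/2$, and set $\omega=ie^{i\pi b}$. Consider the polynomial in $n+1$ variables, with cyclotomic coefficients,
$$P_{n,b}=y\,(x_1-\bar\omega)\prod_{l=2}^n(x_l+i)\ -\ (x_1-\omega)\prod_{l=2}^n(x_l-i)\ .$$
For $b=0$ this is, up to rotations of the variables, a family of Lal\'in \cite{La}. Twists of her family by cube roots of unity have been studied by Nair \cite{Na}. The following formula is proved in the Appendix.

\begin{prop}\label{family}
There are rational numbers $q_1,\dots,q_n$, depending on $n$ and $b$, with $q_n=(-2)^n n$, such that
$$m(P_{n,b})=\sum_{l=1}^n q_l\,S_l(\xi)\ ,\qquad \xi=i^{-n}e^{i\pi b}\ .$$
\end{prop}

\begin{cor}\label{clausen}
For every $n\geq1$ and every root of unity $\xi$ we have $S_n(\xi)\in\Vv_{n+1}$.
\end{cor}

\noindent {\it Proof.} We argue by induction on $n$. By (\ref{absorb}), $m(P_{n,b})\in\Vv_{n+1}$. The terms with $l<n$ in Prop. \ref{family} lie in $\Vv_{l+1}\subset\Vv_{n+1}$. As $q_n\neq0$, the claim holds for the roots of unity in the open half-circle centred at $i^{-n}$. It holds on the opposite half-circle because $S_n(-\xi)=-S_n(\xi)$. At the two remaining points $\xi=\pm i^{1-n}$, the number $\xi^k/i^n$ is purely imaginary for all odd $k$, so $S_n(\xi)=0$. \hfill $\Box$

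\medskip

\noindent {\it Proof of Theorem \ref{weights}.} Let $f$ be the conductor of $\chi$, $\zeta=e^{2i\pi/f}$, and $\tau(\chi)$ the Gauss sum. The functional equation is
$$L(\chi,1-s)=\frac{f^{s-1}\Gamma(s)}{(2\pi)^s}\bigl(e^{-i\pi s/2}+\chi(-1)e^{i\pi s/2}\bigr)\,\tau(\chi)\,L(\chi,s)\ .$$
The factor in parentheses vanishes at $s=n+1$. Differentiating there, we find
$$L'(\chi,-n)=\frac{n!\,f^n}{2}\ \frac{\tau(\chi)L(\chi,n+1)}{(2i\pi)^n}\ ,$$
which is a non-zero real number. Since $\chi$ is real and primitive, $\tau(\chi)\chi(k)=\sum_{a=1}^f\chi(a)\zeta^{ak}$ for all $k$. Remove the Euler factor at $2$ and take real parts:
$$\Bigl(1-\frac{\chi(2)}{2^{n+1}}\Bigr)L'(\chi,-n)=\frac{n!\,f^n}{2^{n+1}}\sum_{a=1}^f\chi(a)\,S_n(\zeta^a)\ .$$
By Cor. \ref{clausen}, $L'(\chi,-n)\in\Vv_{n+1}$. \hfill $\Box$

\section{Regulators of curves}\label{reg}

\noindent Let $X$ be as in Th. \ref{regul}. The form $\eta(a,b)$ is bimultiplicative in $(a,b)$, and it is closed away from the zeros and poles of $a$ and $b$. Its integral on a small loop around a point $p$ is $\pm2\pi$ times the logarithm of the modulus of the tame symbol $(a^{{\rm ord}_pb}/b^{{\rm ord}_pa})(p)$. This symbol is an algebraic number. Hence
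$$\langle\gamma\,;a,b\rangle=\frac{1}{2\pi}\int_\gamma\eta(a,b)\quad {\rm mod}\ \Ll$$
depends only on the class of $\gamma$ in $H_1(X(\mc);\mz)$. By (\ref{absorb}), it makes sense to say that a class mod $\Ll$ belongs to $\Mm_2$. We write $\equiv$ for equality mod $\Ll$.

\medskip

\noindent {\bf Approximation.} Let $Z\subset X(\mc)$ be a finite disjoint union of smooth circles, or a closed annulus. Every function holomorphic near $Z$ is a uniform limit on $Z$ of elements of $\Qb(X)$. Indeed, choose a finite set $\Sigma\subset X(\Qb)\setminus Z$ which meets every component of the complement of $Z$. By the Runge theorem for open Riemann surfaces \cite[\S 25]{Fo}, we can approximate by functions holomorphic on the affine curve $X\setminus\Sigma$. These are restrictions of entire functions on an ambient affine space, and so they are limits of polynomials with algebraic coefficients.

\medskip

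\noindent {\bf Level curves.} Let $x,y\in\Qb(X)^*$, with $x$ non-constant. We call a rational $r>0$ \emph{regular} if the level set $\{|x|=r\}$ contains no critical point of $x$ and no zero or pole of $y$. This excludes only finitely many values. The level set is then a disjoint union of circles $c$, which we orient by increasing $\arg x$. Their sum bounds $\{|x|\leq r\}$. Put
$$I_c(y)=\frac{1}{2\pi}\int_c\log|y|\ d\arg x\ ,\qquad \mu_r(y)=\frac{1}{2\pi}\int_{|x|=r}\log^+|y|\ d\arg x\ .$$
The term $\log|x|\,d\arg y$ of $\eta(x,y)$ contributes an integer multiple of $\log r$. Thus
\begin{equation}\label{Ic}
I_c(y)\equiv-\langle c\,;x,y\rangle\ .
\end{equation}
We also have
\begin{equation}\label{mu}
\mu_r(y)\in\Mm_2\ .
\end{equation}
To see this, take the characteristic polynomial of $y$ over $\Qb(x)$ and clear its denominators by some $\ell\in\Qb[x]$. We get $P\in\Qb[x,Y]$ with $m(P(rx,Y))=m(\ell(rx))+\mu_r(y)$. As $m(\ell(rx))\in\Ll$, (\ref{mu}) follows from (\ref{absorb}).

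\smallskip

\noindent The next lemma isolates a single circle. This needs an auxiliary function, whose contribution we cancel on a second level set.

\begin{lem}\label{oval}
If $c$ is a component of a regular level set of $|x|$, then both $\langle c\,;x,y\rangle$ and $-\langle c\,;x,y\rangle$ belong to $\Mm_2$.
\end{lem}

\noindent {\it Proof.} Let $r$ be the level of $c$. Choose a regular $r'\neq r$ so close to $r$ that $x$ has no critical point between the two levels. Let $c'$ be the component of level $r'$ isotopic to $c$ between these levels. Approximating a locally constant function, we find $g\in\Qb(X)^*$, without zeros or poles on the two level sets, such that:

\smallskip

at level $r$, $|g|>1$ on $c$ and $|g|<1$ on the other components;

at level $r'$, $|g|<1$ on $c'$ and $|g|>1$ on the other components.

\smallskip

\noindent For a large integer $N$, the function $yg^N$ satisfies the same inequalities as $g$ at level $r$. Therefore
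$$\mu_r(yg^N)=I_c(y)+NI_c(g)\ ,\qquad \mu_{r'}(g^N)=N\sum_{c''\neq c'}I_{c''}(g)\ ,$$
where $c''$ runs over the components of level $r'$. The cycle $\sum_{c''\neq c'}c''$ is homologous to $-c'$, hence to $-c$. By (\ref{Ic}), $\mu_{r'}(g^N)\equiv-NI_c(g)$. So
$$-\langle c\,;x,y\rangle\equiv I_c(y)\equiv\mu_r(yg^N)+\mu_{r'}(g^N)\ ,$$
and this lies in $\Mm_2$ by (\ref{mu}). Replacing $y$ by $1/y$ gives the other sign. \hfill $\Box$

\medskip

\noindent {\it Proof of Theorem \ref{regul}.} Every class in $H_1(X(\mc);\mz)$ is a sum of classes of oriented simple closed curves. So we may assume that $\gamma$ is such a curve. Take an annular neighbourhood of it containing no zero or pole of $a$ or $b$. Uniformize this annulus by a coordinate $w$, so that $\gamma$ is homologous to the circle $|w|=1$, oriented by $\arg w$.

\noindent Let $Z$ be a closed round annulus around this circle. Approximate $w$ on $Z$ by some $z\in\Qb(X)$. Then $z=we^{\phi}$ on $Z$, where $\phi$ is holomorphic and as small as we like. Also $a=w^ke^{\psi}$ on $Z$, for an integer $k$ and a holomorphic $\psi$. For a large integer $N$ put $x=z^Na$. On $Z$ we have
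$$x=w_1^{N+k}\ ,\qquad w_1=w\,\exp\Bigl(\frac{N\phi+\psi}{N+k}\Bigr)\ .$$
By the Cauchy estimates, $z$ and $w_1$ are $C^1$-close to $w$ on a smaller annulus. Hence, for regular $r$ close to $1$, each of the level sets $\{|z|=r\}$ and $\{|x|=r\}$ has a component homologous to $\gamma$. Now
$$\langle\gamma\,;a,b\rangle=\langle\gamma\,;x,b\rangle-N\langle\gamma\,;z,b\rangle\ ,$$
and Lemma \ref{oval} applies to both terms. \hfill $\Box$

\medskip

\noindent {\it Proof of Corollary \ref{ell}.} We use Beilinson's theorem on modular curves \cite{Be,SS} and the modularity of $E$ \cite{BCDT}. Together they give functions $a_i,b_i\in\mq(E)^*$, rational numbers $q_i$, and an integral cycle $\gamma$ on $E(\mc)$, such that
$$L'(E,0)=\frac{1}{2\pi}\sum_i q_i\int_\gamma\eta(a_i,b_i)\ .$$
Replacing $b_i$ by $1/b_i$ when necessary, we may assume that $q_i>0$. Then $L'(E,0)\in\Mm_2$ by Th. \ref{regul}. This number is not zero, as it is a non-zero multiple of $L(E,2)$. \hfill $\Box$

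\section{Complements}\label{comp}

\noindent {\bf Hyperbolic volumes.} Boyd \cite{Bo2} observed that $\pi$ times the Mahler measure of an $A$-polynomial equals the volume of the manifold in some examples, but not in general. If other polynomials are allowed, there is no exception.

\begin{cor}\label{vol}
For every orientable non-compact hyperbolic $3$-manifold $M$ of finite volume there is $P\in\mq[x,y]$ with $\pi\,m(P)=2\Vol(M)$.
\end{cor}

\noindent {\it Proof.} By Prop. \ref{sum}, the polynomial $\prod_e\lambda(e)^{-w(e)}\prod_\Delta(a_\Delta+b_\Delta x+c_\Delta y)$ has measure $\Vol(M)/\pi$. Its coefficients are real and algebraic, so Th. \ref{descent} applies. \hfill $\Box$

\medskip

\noindent {\bf The Bloch group.} When some tetrahedra are negatively oriented, we still get rational functions.

\begin{prop}\label{bloch}
Let $z_i\in\Qb\setminus\{0,1\}$ and $n_i\in\mz$ satisfy $\sum_in_i\,z_i\wedge(1-z_i)=0$ in $(\bigwedge^2\Qb^{\,*})\otimes\mq$. Then $\frac1\pi\sum_in_iD(z_i)\in\Vv_2$.
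\end{prop}

\noindent {\it Proof.} Put $\theta(u,v)=\arg u\,\log|v|-\arg v\,\log|u|$, with principal arguments. Modulo $\pi\Ll$, this is an alternating bimultiplicative map on $\Qb^{\,*}$ with values in a $\mq$-vector space. Hence $\sum_in_i\,\theta(z_i,1-z_i)\in\pi\Ll$. If $z$ is not real, (\ref{CM}) for the triangle $0,1,z$ gives
$$D(z)+\theta(z,1-z)=\pm\,\pi\,m(1+|z|x+|1-z|y)\ ,$$
with the sign of ${\rm Im}\,z$. If $z$ is real and algebraic, the left-hand side lies in $\pi\Ll$. We conclude by (\ref{absorb}). \hfill $\Box$

\medskip

\noindent The volume of a closed orientable hyperbolic $3$-manifold is a rational multiple of such a sum $\sum_in_iD(z_i)$ \cite{NY}. So it belongs to $\pi\Vv_2$.

\medskip

\noindent {\bf On the strong conjecture.} Clearing the denominator in (\ref{poly}) gives $P_0\in\mz[x,y]$ and a positive integer $N$ such that
$$m(P_0)=\frac{2j}{3}\,d_f+\log N\ .$$
The term $\log N$ is all that separates Th. \ref{main} from the strong form of Conj. \ref{chin}. It is absent when all the $\lambda(e)$ equal $1$, but we do not know how to remove it in general. The same kind of term appears when one clears denominators in Cor. \ref{ell}. For $n\geq2$, we do not know whether $R$ in Th. \ref{weights} can always be taken to be a polynomial.

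\bigskip

\noindent {\bf \Large Appendix: two integrals}

\bigskip

\noindent {\bf The triangle formula.} We have $m(a+bx+cy)=\frac{1}{2\pi}\int_0^{2\pi}\log\max(|a+be^{i\theta}|,c)\,d\theta$. The set where $|a+be^{i\theta}|<c$ has length $2\gamma$. Hence $\pi\,\partial m/\partial\log c=\gamma$, and likewise for $a$ and $b$. Put $F=\pi m-\alpha\log a-\beta\log b-\gamma\log c$. The law of sines and the relation $d\alpha+d\beta+d\gamma=0$ give
$$dF=-\log(2\sin\alpha)\,d\alpha-\log(2\sin\beta)\,d\beta-\log(2\sin\gamma)\,d\gamma\ .$$
This is $dV$, because $V$ is the sum of the values of the Lobachevsky function at $\alpha,\beta,\gamma$. Both $F$ and $V$ tend to $0$ when $c\to a+b$. This proves (\ref{CM}).

\medskip

\noindent {\bf Proof of Proposition \ref{family}.} Let $U$ be the function on the $n$-torus
$$U=\log\Bigl|\frac{x_1-\omega}{x_1-\bar\omega}\Bigr|+\sum_{l=2}^n\log\Bigl|\frac{x_l-i}{x_l+i}\Bigr|\ ,$$
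and denote by $\mathbb{E}$ the mean on that torus. The coefficient of $y$ in $P_{n,b}$ has measure $0$, and $\mathbb{E}(U)=0$. So $m(P_{n,b})=\mathbb{E}(\max(U,0))=\mathbb{E}|U|/2$.

\smallskip

\noindent The map $x\mapsto\bar\omega(x-\omega)/(x-\bar\omega)$ sends the unit disc onto the upper half-plane, and $0$ to $\omega$. For real $t$, the bounded harmonic function on the half-plane with boundary values $|s|^{it}$ is
$$\rho e^{i\theta}\longmapsto\rho^{it}\,\frac{\cosh(t(\theta-\pi/2))}{\cosh(\pi t/2)}\ .$$
We evaluate it at $\omega$ for $x_1$, and at $i$ for the other variables. This gives
$$\Phi(t):=\mathbb{E}(e^{itU})=\frac{\cosh(\pi bt)}{\cosh^n(\pi t/2)}\ .$$
From $|u|=\frac1\pi\int_\mr(1-\cos tu)\,t^{-2}dt$ we deduce
$$m(P_{n,b})=\frac{1}{2\pi}\int_\mr\frac{1-\Phi(t)}{t^2}\,dt\ .$$
The integrand is regular at $0$. On the lines ${\rm Im}\,t=2K$, with $K$ a positive integer, we have $|\Phi|\leq1$. Also $\Phi\to0$ when ${\rm Re}\,t\to\pm\infty$. Shifting the contour upwards, we obtain
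$$m(P_{n,b})=-i\sum_{k\geq1,\ k\ {\rm odd}}{\rm Res}_{t=ik}\ \frac{\Phi(t)}{t^2}\ .$$
Define rational numbers $c_l$ by the Laurent expansion
$$\frac{e^{b\sigma}}{\sinh^n(\sigma/2)}=\sum_{l\leq n}c_l\,\sigma^{-l}\ ,\qquad c_n=2^n\ .$$
Replacing $b$ by $-b$ multiplies $c_l$ by $(-1)^{n+l}$. For odd $k$ and $t=ik+s$, one has $\cosh(\pi t/2)=i^k\sinh(\pi s/2)$. One also has $i^{-kn}e^{i\pi bk}=\xi^k$ and $i^{-kn}e^{-i\pi bk}=(-1)^n\bar\xi^k$. Therefore
$$\Phi(ik+s)=\sum_{l\leq n}c_l\,(\pi s)^{-l}\ \frac{\xi^k+(-1)^l\bar\xi^k}{2}\ ,\qquad \frac{1}{(ik+s)^2}=\sum_{l\geq1}\frac{l\,(-s)^{l-1}}{(ik)^{l+1}}\ .$$
Multiplying the two expansions, we get
$$-i\,{\rm Res}_{t=ik}\ \frac{\Phi(t)}{t^2}=\sum_{l=1}^n(-1)^l\,l\,c_l\ \frac{\xi^k+(-1)^l\bar\xi^k}{2\,(i\pi)^l\,k^{l+1}}\ .$$
The last fraction is the real part of $\xi^k/((i\pi)^lk^{l+1})$. Summing over $k$ proves the proposition, with $q_l=(-1)^l\,l\,c_l$. \hfill $\Box$

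\medskip

\noindent For $b=0$ and $n=1,2$, the formula gives the known values $d_4$ and $7\zeta(3)/\pi^2$ \cite{La}.

\end{document}
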